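\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bn}{\mathbf n}
\newcommand{\bPhi}{\boldsymbol\Phi}

\begin{document}

\title[Convergence of flat flows with forcing]{Convergence of the mean curvature flow with forcing to a fixed union of balls in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

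\begin{abstract}
We study flat flow solutions of $V=-H+f(t)$ in $\R^n$, $n\ge2$. If $f$ is bounded and tends to a positive constant, however slowly, then every flat flow with bounded volume converges in the Hausdorff sense to a finite union of equal, possibly tangent, balls. No translations are needed. The same holds for every volume preserving flat flow. Along the way we prove, in all dimensions, an Alexandrov-type compactness theorem for boundaries whose mean curvature is almost constant in $L^2$.
\end{abstract}

\maketitle

\section{Introduction}

A hypersurface moving by mean curvature may become singular in finite time, so its long time behavior is a question about weak solutions. The flat flows of Almgren, Taylor and Wang \cite{ATW} and of Luckhaus and Sturzenhecker \cite{LS} are limits of an implicit time discretization. They exist for all times and for every bounded initial set of finite perimeter, but they need not be smooth or unique. We determine their asymptotic behavior for the equation
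\begin{equation}\label{flow}
V_t=-H_{E_t}+f(t)\qquad\text{on }\pa E_t\subset\R^n,\qquad \sup_{t\ge0}|f(t)|\le C_0,
\end{equation}
and for its volume preserving counterpart. The definitions are recalled in Section~\ref{sec2}.

\subsection{Long time behavior}
Fusco, Julin and Morini \cite[Theorem 1.3]{FJM} treated the case $n=2$ with $f-c_0\in L^2(0,\infty)$ for some $c_0>0$. They proved that a flat flow with bounded area approaches a union of equal disks whose centers may depend on time, and they suggested that the centers should converge. Their description of the stationary sets was extended to $\R^n$ in \cite{JN2}. To our knowledge their asymptotic theorem has not been.

We prove that the centers converge, and we do so in every dimension and without the integrability assumption. We only require that, for some $c_0>0$,
\begin{equation}\label{f2}
\big|\{t>0:\ |f(t)-c_0|>\delta\}\big|<\infty\qquad\text{for every }\delta>0 .
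\end{equation}
This holds if $f(t)\to c_0$, and also if $f-c_0\in L^p(0,\infty)$ for some $p<\infty$.

\begin{theorem}\label{thm1}
Let $n\ge2$, let $E_0\subset\R^n$ be a bounded set of finite perimeter and assume \eqref{f2}. Let $(E_t)_t$ be a flat flow of \eqref{flow} starting from $E_0$ with $\sup_t|E_t|<\infty$, and set $r=(n-1)/c_0$. Then either $E_t$ is empty for all large $t$, or there are points $x_1,\dots,x_N$, with $|x_i-x_j|\ge2r$ for $i\ne j$, such that $F=\bigcup_{i=1}^NB_r(x_i)$ satisfies
\begin{equation}\label{conv}
\lim_{t\to\infty}\ \sup_{x\in E_t\Delta F}d_{\pa F}(x)=0,\qquad \lim_{t\to\infty}P(E_t)=P(F).
\end{equation}
\end{theorem}

The volume bound is needed because large balls expand forever. Tangent balls do occur as limits, by \cite[Theorem 1.4]{FJM}.

\subsection{The volume preserving flow}
Here $f(t)$ is replaced by the average of $H_{E_t}$. Flat flows were constructed in \cite{MSS} by penalization and in \cite{Jul} with an exact constraint. Convergence to a union of balls is known for $n\le3$ up to translations of the components \cite{JN}. It is known without translations, and with an exponential rate, for $n=2$ \cite{JMPS}, and for $n=3$ if the balls stay at positive distance from each other \cite{JMOS}; see also \cite{AJJ}. In arbitrary dimension it is known for the scheme with a fixed time step \cite{MPS} and for a phase field model \cite{BMR}. The next result settles the remaining cases.

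\begin{theorem}\label{thm2}
Let $n\ge2$ and let $(E_t)_t$ be a volume preserving flat flow, in the sense of \cite{MSS} or of \cite{Jul}, starting from a bounded set of finite perimeter $E_0\subset\R^n$ with $|E_0|>0$. Then \eqref{conv} holds for a finite union $F$ of disjoint open balls of equal radii with $|F|=|E_0|$. If the closures of the balls are disjoint, then $|E_t\Delta F|\le Ce^{-ct}$ for some $C,c>0$.
\end{theorem}

\subsection{Almost critical sets}
Critical sets of the isoperimetric problem are unions of equal balls \cite{DM}. The flow, however, only provides sets whose mean curvature is almost constant in $L^2$. The known compactness theorems for such sets require more: a lower bound on the mean curvature \cite{CM,DMMN,Pog}, convergence of the perimeters \cite{DM}, or control in $L^{n-1}$ \cite{JN,San}. The sharp $L^2$ estimate of \cite{FZ} assumes closeness to a single ball. This is the reason for the restriction $n\le3$ in \cite{JN}, and we remove it.

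\begin{theorem}\label{thm3}
Let $n\ge 2$ and let $E_j\subset B_R$ be open sets of class $C^{2,\alpha}$ or, more generally, admissible sets in the sense of Definition~\ref{adm}. If $\|H_{E_j}-(n-1)\|_{L^2(\pa E_j)}\to0$, then along a subsequence $|E_j\Delta F|\to0$ and $P(E_j)\to P(F)$, where $F$ is a union of $N\ge0$ disjoint open unit balls.
\end{theorem}

The idea behind Theorems~\ref{thm1} and \ref{thm2} is that the necks joining almost tangent balls can only pull them together. Put $\lambda=\frac{(n-1)P(E)}{n|E|}$, $\eps=\|H-\lambda\|_{L^2}$ and $\theta=\int_{\pa E}(\lambda-H)+C_1\eps^2$. We show that $\theta$ is nonnegative and controls the distance of $E$ from a union of balls. We then define centers $\by=(y_1,\dots,y_N)$ and prove discrete versions of
\[
|\dot\by|\le C\theta,\qquad \frac{d}{dt}|\by|^2\le-c\theta+C\eps^2+C|f-\lambda|\theta,\qquad
\frac{d}{dt}\frac{P(E_t)}{|E_t|^{1-1/n}}\le-c\eps^2+C|f-\lambda|\theta .
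\]
When $|f-\lambda|$ is small, these inequalities force the path of the centers to have finite length.

Several tools come from earlier work. The torsion function and its $P$-function go back to Weinberger \cite{Wei} and were applied to bubbling in \cite{CM,DMMN,Pog}. Our weighted version of this method is in the spirit of \cite{AM}. Lemma~\ref{confine} is a discrete form of the reflection method of \cite{CG,KK}. Proposition~\ref{step} uses a calibration of the incremental problem, which originates in \cite{Cha}. De Gennaro and Stuvard \cite{DS} recently used this calibration to prove Brakke's inequality for unforced flat flows when $n\le7$. We need a less precise statement, but in all dimensions and with a forcing term or a constraint, and we prove it directly.

We obtain no rate of convergence when the limit contains tangent balls. Also, if \eqref{f2} is weakened to $\int_t^{t+1}|f-c_0|\to0$, our argument only gives convergence up to translations (Proposition~\ref{close}).

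\section{Notation and preliminary results}\label{sec2}

We write $\omega_n=|B_1|$ and identify a set with its points of density one. The signed distance $\bar d_E$ is negative inside $E$, and $d_{\pa E}=|\bar d_E|$. Integrals over $\pa E$ are taken with respect to the perimeter measure $\mu_E$. The outer normal is $\nu$, and $H$ is the sum of the principal curvatures $\varkappa_j$.

\begin{definition}\label{adm}
A nonempty bounded open set $E$ of finite perimeter is \emph{admissible} if the following hold. It is of class $C^{2,\alpha}$ outside a closed set $\Sigma\subset\pa E$ of Hausdorff dimension at most $n-8$. The function $H$ is bounded and is the distributional mean curvature of $E$. No point of $\Sigma$ lies on the boundary of an open ball disjoint from $\pa E$.
\end{definition}

For an admissible set $E\subset B_R$ we put
\[
r=\frac{n|E|}{P(E)},\qquad\lambda=\frac{n-1}{r},\qquad w=H-\lambda,\qquad\eps=\|w\|_{L^2(\pa E)},\qquad\M=-\int_{\pa E}w .
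\]
Minkowski's identity $\int_{\pa E}H\,x\cdot\nu=(n-1)P(E)$ gives, for every $\kappa\in\R$,
\begin{equation}\label{mink}
\int_{\pa E}w\,x\cdot\nu=0,\qquad
n|E||\kappa-\lambda|=\big|n\kappa|E|-(n-1)P(E)\big|\le R\sqrt{P(E)}\,\|H-\kappa\|_{L^2}.
\end{equation}
A point with $\bar d_E=t\neq0$ has the form $x+t\nu(x)$, where $x\in\pa E\setminus\Sigma$ and $1+t\varkappa_j(x)\ge0$ for all $j$. There the Jacobian satisfies $\prod_j(1+t\varkappa_j)\le e^{tH}$. Hence, by the area formula,
\begin{equation}\label{par}
\mu_{\{\bar d_E<t\}}\le\Ha^{n-1}\llcorner\{\bar d_E=t\}\le\tilde\mu^t:=(x+t\nu)_\#\big(e^{tH}\mu_E\big).
\end{equation}

Fix a time step $h>0$. Given $E_k$, put $d_k=\bar d_{E_k}$ and let $E_{k+1}$ be any minimizer of
\begin{align}
&P(G)+\frac1h\int_Gd_k\,dx-f_k|G|,&& f_k=\frac1h\int_{kh}^{(k+1)h}f,\tag{F}\\
&P(G)+\frac1h\int_Gd_k\,dx+\Lambda\big||G|-m\big|,&& m=|E_0|,\tag{V}
\end{align}
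in the forced and in the volume preserving case respectively. Here $\Lambda=h^{-1/2}$ in \cite{MSS} and $\Lambda=+\infty$ in \cite{Jul}. If an iterate is empty, so are the following ones. Put $k(t)=\lceil t/h\rceil$ and $E^h_t=E_{k(t)}$. A \emph{flat flow} $(E_t)_t$ is an $L^1$ limit of $(E^h_t)_t$ along a sequence $h\to0$. By the H\"older estimate in time, the convergence is locally uniform in $t>0$. From now on $h$ is a small element of this sequence, and an integer subscript refers to an iterate. Thus $\lambda_k,\eps_k,\M_k$ are the above quantities for $E_k$.

We use the following known facts; see \cite[Section 2]{FJM}, \cite[Section 3]{MSS}, \cite{Jul} and \cite{Ma}. The perimeters $P(E^h_t)$ are bounded on bounded time intervals, uniformly in $h$. The nonempty iterates $E_{k+1}$ are almost minimizers of the perimeter and are admissible. (A minimizing cone contained in a half-space is flat, which gives the last condition in Definition~\ref{adm}.) Moreover,
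\begin{gather}
|d_k|\le C\sqrt h\ \text{ on }(E_k\Delta E_{k+1})\cup\pa E_{k+1},\qquad|f_k|\le C/\sqrt h,\label{dist}\\
d_k=h(f_k-H)\ \text{ on the regular part of }\pa E_{k+1},\label{EL}\\
\min\{|B_\rho(x)\cap E_{k+1}|,|B_\rho(x)\setminus E_{k+1}|\}\ge c\rho^n,\qquad\mu_{E_{k+1}}(B_\rho(x))\le C\rho^{n-1},\label{dens}
\end{gather}
the last for $x\in\pa E_{k+1}$ and $\rho\le c\sqrt h$. In case (V), $f_k$ denotes the Lagrange multiplier, and $|f_k|=h^{-1/2}$ whenever $|E_{k+1}|\ne m$. In particular $|H|\le C/\sqrt h$ on $\pa E_k$ for $k\ge1$.

For $k\ge1$ and $|t|\le\sqrt h$ we set
\[
E_k^t=\{d_k<t\},\qquad\D^t_k(G)=\frac1h\int_{G\Delta E^t_k}|d_k-t|\,dx,\qquad\D_k=\D_k^0(E_{k+1}).
\]
The following estimates are variants of those in \cite{LS,MSS}.

\begin{lemma}\label{basic}
If $L\ge1$ and $G\Delta E_k\subset\{|d_k|\le L\sqrt h\}$, then
\[
|G\Delta E_k^t|^2\le C_L\,h\,P(E_k)\,\D^t_k(G).
\]
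Moreover, $h\int_{\pa E_{k+1}}(f_k-t/h-H)^2\le C\,\D^t_k(E_{k+1})$.
\end{lemma}

\begin{proof}
By \eqref{par} and the coarea formula, $|G\Delta E^t_k|\le C_LP(E_k)\,l+h\D^t_k(G)/l$ for all $l>0$. Optimizing in $l$ gives the first claim.

For the second, cover $\pa E_{k+1}\cap\{d_k\neq t\}$ with bounded overlap by balls $B=B_\rho(x)$, where $x\in\pa E_{k+1}$ and $\rho=c|d_k(x)-t|$. On such a ball $d_k-t$ has constant sign and size comparable to $\rho$. So \eqref{dens} gives $\int_{B\cap\pa E_{k+1}}(d_k-t)^2\le C\int_{B\cap(E_{k+1}\Delta E_k^t)}|d_k-t|$. Sum over the balls and use \eqref{EL}.
\end{proof}

\begin{lemma}\label{confine}
If $E_0\subset B_{R_0}$, then $|x|\le2R_0+(|E_k|/\omega_n)^{1/n}$ for all $k$ and all $x\in E_k$.
\end{lemma}

\begin{proof}
Consider the half-spaces $\Pi=\{x\cdot e>t\}$ with $|e|=1$ and $t>R_0$, and let $\sigma$ be the reflection in $\pa\Pi$. We prove by induction that $\sigma(E_k\cap\Pi)\subset E_k$ for all such $\Pi$. This is trivial for $k=0$. If it holds for $k$, then $d_k\circ\sigma\le d_k$ in $\Pi$.

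Let $S=\Pi\cap E_{k+1}\setminus\sigma E_{k+1}$. The polarized set $(E_{k+1}\setminus S)\cup\sigma S$ has the same volume as $E_{k+1}$ and no larger perimeter. By minimality, $d_k\circ\sigma=d_k$ a.e.\ in $S$. Suppose $|S|>0$. Then some $x\in\Pi\cap E_{k+1}$ has $\sigma x\notin\overline{E_{k+1}}$. This condition is open in $(x,\Pi)$, so $d_k(\sigma'x)=d_k(x)$ for all reflections $\sigma'$ near $\sigma$. Hence $d_k$ is constant near $\sigma x$. This is impossible: $|\nabla d_k|=1$ a.e.\ off $\pa E_k$, we have $|\pa E_k|=0$ for $k\ge1$, and $d_0(x)>0$. The induction is complete.

If $x\in E_k$ and $|y|<|x|-2R_0$, the hyperplane bisecting $x$ and $y$ has distance at least $(|x|-|y|)/2>R_0$ from the origin. Thus $y\in E_k$, and the claim follows.
\end{proof}

For smooth functions $\psi,\phi$ we define a weighted energy and its first variation by
\[
\Phi(E)=\int_{\pa E}\psi+\int_E\phi\,dx,\qquad J=\psi H+\pa_\nu\psi+\phi\quad\text{on }\pa E .
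\]
We also put $I(E)=P(E)|E|^{1/n-1}$. The next proposition is a chain rule for $\Phi$ along one step of the scheme.

\begin{proposition}\label{step}
Let $k\ge2$. Assume that $E_k,E_{k+1}\subset B_R$ have perimeter at most $M$ and volume at least $1/M$. In case {\rm(V)} assume $|E_k|=|E_{k+1}|=m$. Put $a_k=f_k-\lambda_k$ in case {\rm(F)}, $a_k=0$ in case {\rm(V)}, and
\[
\kappa_k=f_k-a_k,\qquad e_k=h^{5/4}+h^2\int_{\pa E_k}H^2 .
\]
Then there is a number $\gamma_k\in[e_k,C]$ such that
\begin{gather}
h\|H-\kappa_k\|^2_{L^2(\pa E_{k+1})}+h|\kappa_k-\lambda_{k+1}|^2+h\eps_{k+1}^2\le C\gamma_k,\label{s1}\\
I(E_{k+1})-I(E_k)\le-c\gamma_k+Ch|a_k||\M_k|+Ce_k,\label{s2}\\
\Phi(E_{k+1})-\Phi(E_k)=ha_k\int_{\pa E_k}J+h\int_{\pa E_{k+1}}(\kappa_k-H)J+O(\gamma_k),\label{s3}
\end{gather}
the last whenever $\|\psi\|_{C^2}+\|\phi\|_{C^2}\le1$. The constants do not depend on $h$ or $k$.
\end{proposition}

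\begin{proof}
We drop the index $k$ and mark quantities of $E_{k+1}$ with a prime. Put $\tilde E=E^{ha}$, $\tilde d=d-ha$, $\tilde\D=\D^{ha}$ and $\E_\lambda(G)=P(G)-\lambda|G|$. Note that $|a|\le C$ and $e\le Ch$. We go from $E$ to $E'$ through $\tilde E$.

\emph{Step 1: from $E$ to $\tilde E$.} Let $|t|\le Ch$. Then $|E^t\Delta E|\le Ch$ and $P(E^t)\le\tilde\mu^t(\R^n)\le P(E)+C\sqrt h$. In case (F), testing the minimality of $E$ with $E^t$ and using \eqref{dist} also gives $P(E^t)\ge P(E)-C\sqrt h$. So in that case the nonnegative measure $\tilde\mu^t-\mu_{E^t}$ has mass at most $C\sqrt h$, and the coarea formula yields
\[
\int_{\tilde E}\phi-\int_E\phi=ha\int_{\pa E}\phi+O(h^{3/2}).
\]
Let $\alpha\ge0$ be the mass of $\tilde\mu^{ha}-\mu_{\tilde E}$. Expanding $\psi(x+t\nu)e^{tH}$ in $t$ we obtain
\begin{equation}\label{half}
\Phi(\tilde E)-\Phi(E)=ha\int_{\pa E}J+O(\alpha+e),\qquad\E_\lambda(\tilde E)-\E_\lambda(E)=-ha\M-\alpha+O(e).
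\end{equation}
In case (V) this is trivial, with $\alpha=0$.

Put $\beta=\E_\lambda(\tilde E)-\E_\lambda(E')$ and $\gamma=\alpha+\beta+e$. By minimality $\tilde\D(E')\le\beta$, so \eqref{s1} follows from Lemma~\ref{basic} and \eqref{mink}. With $\delta=|E'|-|E|$, \eqref{half} gives
\[
P(E')=P(E)+\lambda\delta-\gamma-ha\M+O(e).
\]
In particular $\gamma\le C$. Furthermore $P(E)+\lambda\delta=P(E)(|E'|/|E|)^{1-1/n}+O(\delta^2)$, and $\delta^2\le Ch^2+Ch\beta$ by Lemma~\ref{basic}. This proves \eqref{s2}.

\emph{Step 2: an unconstrained lower bound.} Let $U=\{|d|\le L\sqrt h\}$, with $L\geq1$ so large that $E\Delta E'\subset U$. Call $G$ a competitor if $G\Delta E\subset U$. We claim that, for a constant $K\ge1$ and all competitors,
\begin{equation}\label{lower}
\mathcal G(G):=\E_\lambda(G)+K\tilde\D(G)\ge\mathcal G(\tilde E)-2\beta .
\end{equation}
In case (F) this holds with $K=1$, since $E'$ minimizes $\E_\lambda+\tilde\D$.

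In case (V) put $\delta=|G|-m$. Then $|\delta|\le C\sqrt h$ and $\delta^2\le Ch\tilde\D(G)$. The dilation by $\varrho=(m/|G|)^{1/n}$ moves the relevant points by at most $l=C|\delta|$. If $\varrho x\in(\varrho G)\Delta E$ and $|d(\varrho x)|>2l$, then $x\in G\Delta E$ and $|d(\varrho x)|\le2|d(x)|$. Since $|\{|d|\le2l\}|\le Cl$, it follows that $\tilde\D(\varrho G)\le C\tilde\D(G)+Cl^2/h\le C\tilde\D(G)$. The minimality of $E'$ now gives
\[
P(G)\ge\varrho^{1-n}P(E')-C\tilde\D(G)\ge P(E')+\lambda'\delta-C\tilde\D(G).
\]
Here $|\lambda-\lambda'|\le C\beta$, because $\beta=P(E)-P(E')$. So $|\lambda-\lambda'||\delta|\le\beta$, and \eqref{lower} follows.

\emph{Step 3: an approximate calibration.} Up to a constant, $\mathcal G(G)=P(G)+\int_Gg$, where $g=K\tilde d/h-\lambda$. Let $\mathcal K$ be the convex, weak$^*$ compact set of functions $0\le v\le1$ that equal $\one_E$ off $U$. By the coarea formula and the minimax theorem \cite{Sion},
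\[
\inf_{G\text{ competitor}}\Big(P(G)+\int_Gg\Big)=\min_{v\in\mathcal K}\sup_z\int v(\Div z+g)=\sup_z\min_{v\in\mathcal K}\int v(\Div z+g),
\]
where $z\in C^1_c(\R^n;\R^n)$ and $|z|\le1$. Choose $z$ within $h^2$ of the supremum, and let $v_0\in\mathcal K$ minimize $v(\Div z+g)$ pointwise. For every competitor the measure
\[
\sigma_G=(1-z\cdot\nu_G)\,\mu_G+(\one_G-v_0)(\Div z+g)\,dx
\]
is nonnegative. By \eqref{lower} its mass is at most $\mathcal G(G)-\mathcal G(\tilde E)+2\beta+h^2$. Thus $\sigma_{\tilde E}$ and $\sigma_{E'}$ have mass $O(\gamma)$.

Put $S=E'\Delta\tilde E$, $\chi=\one_{E'}-\one_{\tilde E}$ and $\varphi=\lambda\psi+\phi$. Integrating $\psi$ against $\sigma_{E'}-\sigma_{\tilde E}$ and using $\tilde\D(E')\le\gamma$, we get
\begin{equation}\label{cal}
\Phi(E')-\Phi(\tilde E)=\int\chi\,(\varphi+z\cdot\nabla\psi)\,dx+O(\gamma).
\end{equation}
The same mass bound gives $\int_S|\Div z+g|\le C\gamma$.

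For $|t-ha|\le h$, Step 1 shows that $\sigma_{E^t}$ has mass at most $C(\gamma+\sqrt h)$. Integrating in $t$,
\[
\int_{\{|\tilde d|<h\}}|z-\nabla d|^2\le2\int_{\{|\tilde d|<h\}}(1-z\cdot\nabla d)\le Ch(\gamma+\sqrt h).
\]
Since $|\{|\tilde d|<h\}|\le Ch$ and $|S\cap\{|\tilde d|\ge h\}|\le\tilde\D(E')$, we conclude that
\[
\int_S|z-\nabla d|\le Ch(\gamma+\sqrt h)^{1/2}+2\gamma\le C\gamma .
\]
Therefore, with $W=\varphi z+\nabla\psi$, the right side of \eqref{cal} equals
\[
\int\chi\,W\cdot\nabla\tilde d+O(\gamma)=\int_{\pa E'}\tilde d\,W\cdot\nu-\int\chi\,\tilde d\,\Div W+O(\gamma)=\int_{\pa E'}\tilde d\,(\varphi+\pa_\nu\psi)+O(\gamma).
\]
In the last equality we used $|\tilde d|\le C\sqrt h$ on $S\cup\pa E'$, the bound on $\int_S|\Div z+g|$, and the mass of $\sigma_{E'}$.

Finally, on $\pa E'$ we have $\tilde d=h(\kappa-H)$ and $J-\varphi-\pa_\nu\psi=\psi(H-\lambda)$. Moreover $h\|H-\lambda\|^2_{L^2(\pa E')}\le C\gamma$ by \eqref{s1}, since $\lambda=\kappa$ in case (F) and $|\lambda-\lambda'|\le C\beta$ in case (V). Together with \eqref{half} this proves \eqref{s3}.
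\end{proof}

\section{Almost critical sets and proof of Theorem \ref{thm3}}

In this section $E\subset B_R$ is admissible and $R\ge1$. Let $u\in H^1_0(E)$ solve $-\Delta u=n$, and extend it by zero. Then $0\le u\le R^2/2$, $\Delta u\ge-n$ in $\R^n$, and $u$ is $C^2$ up to $\pa E\setminus\Sigma$. We define
\[
Y=x+\nabla u,\qquad A=\nabla Y=\mathrm{Id}+\nabla^2u,\qquad s=\sqrt{|\nabla u|^2+2u},\qquad q=|\nabla u|\ \text{ on }\pa E .
\]
If $E$ is a ball, then $Y$ is its center and $s$ is its radius. In general $A$ is trace-free, and
\begin{equation}\label{Pf}
s\nabla s=A\nabla u,\qquad\Delta(s^2/2)=|A|^2,\qquad\pa_\nu s=(n-1)-Hq\ \text{ on }\pa E\setminus\Sigma .
\end{equation}

We first check that the singular set does not affect integration by parts. Nearest points of $\pa E$ are regular, so $\rho=d_{\pa E}$ satisfies $\Delta\rho\le b:=\sup|H|$ in $E$ in the sense of distributions. Comparison with a large multiple of $1-e^{-(b+1)\rho}$ gives $u\le C_E\rho$. Hence $\nabla u$ is bounded, by interior estimates.

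Since $\Ha^{n-2}(\Sigma)=0$, there are cut-off functions $\varphi_j$ that vanish near $\Sigma$, tend to $1$ off $\Sigma$, and satisfy $\|\nabla\varphi_j\|_{L^2}\to0$. Testing $\Div(A\nabla u)=|A|^2$ with $\varphi_j^2$ shows that $A\in L^2(E)$. The same cut-offs justify the divergence theorem for locally Lipschitz fields in $L^2(E)$ that are continuous up to $\pa E\setminus\Sigma$, have bounded normal trace, and have integrable or nonnegative divergence. All the fields below are of this kind. The constant $C_E$ is not used again.

In particular $\int_{\pa E}(q-r)=0$. Let $\zeta$ be bounded, locally Lipschitz and continuous up to $\pa E\setminus\Sigma$, with $\nabla\zeta\in L^2(E)$. Applying the divergence theorem to $\zeta^2u\nabla u$ and to $\zeta^2\nabla u$, and then Young's inequality, we get
\begin{align}
\int_E\zeta^2s^2&\le(2n+2)\int_E\zeta^2u+R^4\int_E|\nabla\zeta|^2,\label{hardy}\\
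\int_{\pa E}q\,\zeta^2&\le\int_E(n+s^2)\zeta^2+\int_E|\nabla\zeta|^2 .\label{trace}
\end{align}

\begin{proposition}\label{deficit}
Let $D=\int_E\frac{|A|^2}{1+s}+\int_{\pa E}(q-r)^2$. With constants depending only on $n$ and $R$,
\[
cD\le\frac{r^2}{1+r}\,\M+C\eps^2,\qquad\int_Es^3\le C(1+D),\qquad\int_E\min\{|s-r|,1\}^2\le CD .
\]
\end{proposition}

\begin{proof}
As $A$ is symmetric and trace-free, $|\nabla s|^2\le\frac{n-1}n|A|^2$. So \eqref{Pf} gives $s\Delta s\ge|A|^2/n$. With $g(s)=s/(1+s)$ it follows that $\Div(g(s)\nabla s)\ge|A|^2/(n(1+s))$. On the boundary $s=q$ and $\pa_\nu s=\lambda(r-q)-wq$. We integrate, using that $\int_{\pa E}(q-r)=0$ and that $q\mapsto qg(q)$ is $1$-Lipschitz. The result is
\begin{equation}\label{reilly}
\frac1n\int_E\frac{|A|^2}{1+s}+\frac{\lambda}{1+r}\int_{\pa E}\frac{(q-r)^2}{1+q}\le-\int_{\pa E}w\,q\,g(q)\le\frac{r^2}{1+r}\M+\eps\sqrt D .
\end{equation}

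Next let $K=R\sqrt{2n+2}$ and $\zeta=(\sqrt s-\sqrt K)_+$, so that $|\nabla\zeta|^2\le|A|^2/(1+s)$. Where $\zeta>0$ we have $(2n+2)u\le s^2/2$, so the first term on the right of \eqref{hardy} can be absorbed. Then \eqref{hardy} and \eqref{trace} yield
\[
\int_{E\cap\{s\ge4K\}}s^3+\int_{\pa E\cap\{q\ge4K\}}q^2\le C\int_E\frac{|A|^2}{1+s}.
\]
This proves the second claim. Since $r\le R$ by the isoperimetric inequality, it also shows that the left side of \eqref{reilly} is at least $cD$. The first claim follows. For the third, apply the divergence theorem to $\zeta^2x$ with $\zeta=\min\{|s-r|,1\}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
By \eqref{mink} the perimeters are bounded and $P(E_j)-n|E_j|\to0$. If $P(E_j)\to0$ along a subsequence, take $N=0$. Otherwise $r_j\to1$ and $\eps_j\to0$. By Proposition~\ref{deficit}, $D_j\to0$, the gradients $\nabla u_j$ are bounded in $L^3$, and $\int_{E_j}|A_j|\to0$. The distributional Hessian
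\[
\nabla^2u_j=(A_j-\mathrm{Id})\one_{E_j}\,dx+q_j\,\nu\otimes\nu\,\mu_{E_j}
\]
has bounded mass. So, along a subsequence, $u_j\to u$ strongly in $H^1(\R^n)$ and $E_j\to F$ in $L^1$.

In the limit $\nabla^2u\ge-\mathrm{Id}$, so $u$ is continuous. The third estimate of Proposition~\ref{deficit} gives $|\nabla u|^2+2u=\one_F$ a.e. Passing to the limit in
\[
\nabla(u_j\nabla u_j)=\nabla u_j\otimes\nabla u_j+u_j(A_j-\mathrm{Id})
\]
we find $\nabla^2u=-\mathrm{Id}$ in $\{u>0\}$. Therefore each component of $\{u>0\}$ is a unit ball $B_1(x_i)$, on which $2u=1-|x-x_i|^2$. Since $\nabla u=0$ a.e.\ on $\{u=0\}$, we have $F=\{u>0\}$. Finally $P(E_j)=n|E_j|/r_j\to n|F|=P(F)$.
\end{proof}

The proof also shows that $\sup(u_j-u)_+\to0$. Indeed $\Delta u_j\ge-n$, so $u_j(x)$ exceeds the average of $u_j$ on $B_\rho(x)$ by at most $\rho^2/2$.

We now study sets near a union of balls. A \emph{configuration} is a point $\bx=(x_1,\dots,x_N)\in(B_R)^N$, $N\ge1$, with $|x_i-x_j|\ge2$ for $i\ne j$. We put $F_\bx=\bigcup_iB_1(x_i)$. We say that $E$ is \emph{$\eta$-close} to $\bx$ if
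\[
\bigcup_iB_{1-\eta}(x_i)\subset E\subset\bigcup_iB_{1+\eta}(x_i)\qquad\text{and}\qquad|P(E)-P(F_\bx)|\le\eta .
\]
In this case $r=1+O(\eta)$. By Proposition~\ref{deficit}, for small $\eta$ we can fix $C_1$ so that
\begin{equation}\label{theta}
\theta:=\M+C_1\eps^2\qquad\text{satisfies}\qquad c\,(D+\eps^2+|\M|)\le\theta\le C(\eps+\eps^2).
\end{equation}

A bulk integral cannot distinguish the two sheets of $\pa E$ near a point of tangency. For this reason we define the centers by a combination of a bulk and a surface integral. Fix a smooth function $p$ that vanishes near $0$ and satisfies $p(t)=t^{-n}$ for $t\ge1/2$. For $\by,\xi\in(\R^n)^N$ put
\[
\nu_i(x)=\frac{x-y_i}{|x-y_i|},\qquad Z_i(x)=p(|x-y_i|)\,\xi_i\cdot(x-y_i).
\]

\begin{lemma}\label{test}
There is $\tau_0>0$ with the following property. For $\by$ with $|y_i-y_j|\ge2-\tau_0$, $i\ne j$, there are functions $\psi_{\by,\xi},\phi_{\by,\xi}\in C_c^\infty(\R^n)$, smooth in $(x,\by)$ and linear in $\xi$, such that for every $i$
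\begin{equation}\label{transport}
\psi=0\ \text{ in }B_{1/2}(y_i),\qquad\Div(\psi\nu_i)+\phi=Z_i\ \text{ in }B_{1+\tau_0}(y_i).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $3/2\le|y_i-y_j|\le5/2$, and let $m_{ij}$ be the midpoint of $y_i$ and $y_j$. At $m_{ij}$ the field $\nu_i-\nu_j$ has length $2$ and is normal to the bisecting hyperplane. By the method of characteristics, the linear equation
\[
\Div\big(\psi_{ij}(\nu_i-\nu_j)\big)=Z_i-Z_j,
\]
with $\psi_{ij}=0$ on that hyperplane, has a solution in a ball $B_{2\rho_0}(m_{ij})$ of fixed radius, $\rho_0\le1/10$. This solution is smooth in $(x,\by)$ and linear in $\xi$.

Put $\Omega_i=B_{1+2\tau_0}(y_i)$. For small $\tau_0$ we have $\Omega_i\cap\Omega_j\subset B_{\rho_0}(m_{ij})$. Multiply $\psi_{ij}$ by a cut-off that equals $1$ on this ball and is supported in $B_{2\rho_0}(m_{ij})$. Multiply it also by a cut-off in $|y_i-y_j|$ that equals $1$ below $2+4\tau_0$ and $0$ above $2+5\tau_0$. Whenever the product is nonzero, every other center has distance at least $\sqrt3-O(\tau_0)$ from $m_{ij}$. So its support meets no $\Omega_l$ with $l\ne i,j$.

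Let $\psi$ be the sum of these products over all pairs. The functions $Z_i-\Div(\psi\nu_i)$, defined on the sets $\Omega_i$, agree on the overlaps and define a smooth function on $\bigcup_i\Omega_i$. We obtain $\phi$ by multiplying this function by $1-\prod_i(1-\varphi(x-y_i))$, where $\varphi\in C_c^\infty(B_{1+2\tau_0})$ equals $1$ on $B_{1+\tau_0}$.
\end{proof}

Define $\bPhi(\by;E)\in(\R^n)^N$ by
\[
\bPhi(\by;E)\cdot\xi=\int_{\pa E}\psi_{\by,\xi}+\int_E\phi_{\by,\xi}\,dx,
\]
and let $J_{\by,\xi}$ be the corresponding first variation. For $\by$ near $\bx$, \eqref{transport} and Newton's theorem give
\[
\bPhi(\by;F_\bx)\cdot\xi=\sum_i\int_{B_1(x_i)}Z_i\,dx+\sum_i\int_{\pa B_1(x_i)}\psi\,(1-\nu\cdot\nu_i)=\omega_n(\bx-\by)\cdot\xi+O(|\xi||\bx-\by|^2).
\]
Convergence in $L^1$ together with convergence of the perimeters implies weak$^*$ convergence of the perimeter measures. Hence, if $E$ is $\eta$-close to $\bx$,
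\begin{equation}\label{IFT}
\bPhi(\bx;E)=o(1),\qquad|\nabla_\by\bPhi(\by;E)+\omega_n\mathrm{Id}|\le C|\by-\bx|+o(1),
\end{equation}
where $o(1)\to0$ as $\eta\to0$, uniformly in $E$ and $\bx$. Fix a small $\tau_1\le\min\{\tau_0/2,1/20\}$. For small $\eta$ the map $\bPhi(\cdot\,;E)$ then has exactly one zero $\by(E)$ in $\{|\by-\bx|\le\tau_1\}$, and $|\by(E)-\bx|=o(1)$. We call $\by(E)$ the \emph{centers} of $E$.

\begin{proposition}\label{static}
There is $\eta_0>0$ such that, if $E$ is $\eta_0$-close to a configuration and $\by=\by(E)$, then
\[
\Big|\int_{\pa E}J_{\by,\xi}\Big|\le C|\xi|\min\{\theta,\eps\},\qquad\Big|\int_{\pa E}wJ_{\by,\xi}\Big|\le C|\xi|\theta,\qquad\int_{\pa E}wJ_{\by,\by}\ge c\theta-C\eps^2 .
\]
The constants depend only on $n$, $N$ and $R$.
\end{proposition}

\begin{proof}
By linearity we may assume $|\xi|\le C$. If $\eps$ exceeds a fixed $\eps_0>0$, then $\theta$ is comparable to $\eps^2$, and all three claims follow from $|J|\le C(1+|w|)$. So let $\eps\le\eps_0$. Then $\theta\le C\eps$.

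\emph{Step 1: $Y$ is close to $N$ constants.} Let $\tau=1/(32(n+1))$ and $K_i=B_{1-\tau}(x_i)$, and let $\bar y_i$ be the average of $Y$ on $K_i$. Take $\eta_0$ and $\eps_0$ small. By the proof of Theorem~\ref{thm3} and the remark after it, $|\bar\by-\bx|\le\tau_1$ and $u\le2\tau$ outside $\bigcup_iK_i$. On $K_i$ the function $s$ is bounded by interior estimates, so Poincar\'e's inequality gives $\int_{K_i}|Y-\bar y_i|^2\le CD$.

Let $\zeta=\min\{1,|Y-\bar y_1|,\dots,|Y-\bar y_N|\}$. Since $s\le C$ where $\zeta<1$, we have $\int_E|\nabla\zeta|^2\le CD$. By \eqref{hardy}, $\int_E\zeta^2s^2\le\frac18\int_E\zeta^2+CD$. Proposition~\ref{deficit} gives $|E\cap\{s<1/2\}|+\mu_E(\{q<1/2\})\le CD$. Thus $\int_E\zeta^2\le4\int_E\zeta^2s^2+CD$. Combining these estimates with \eqref{trace},
\begin{equation}\label{poinc}
\int_E\zeta^2+\int_{\pa E}\zeta^2\le CD .
\end{equation}

\emph{Step 2: localized integration by parts.} Let $\by$ be any point with $|\by-\bx|\le\tau_1$, and put $Q=\theta+|\by-\bar\by|^2$. Let $\chi_i=\chi(|Y-y_i|)$, where $0\le\chi\le1$ is smooth, equals $1$ on $[0,\frac1{20}]$ and vanishes on $[\frac1{10},\infty)$. The $\chi_i$ have disjoint supports. Since $Y=x-q\nu$ on $\pa E$, \eqref{poinc} gives
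\begin{equation}\label{label}
\int_E\Big(1-\sum_i\chi_i\Big)+\int_{\pa E}\Big(1-\sum_i\chi_i\Big)+\sum_i\int_{\pa E}\chi_i\big(|x-y_i-r\nu|^2+|\nu-\nu_i|^2\big)\le CQ .
\end{equation}
By \eqref{poinc} the set $\{\frac1{20}\le|Y-y_i|\le\frac1{10}\}$ has measure at most $CQ$, and $s\le C$ on it. Hence $\int_E|\nabla\chi_i|(1+|A|)\le CQ$.

We claim that, for every vector field $X$ with $\|X\|_{C^2}\le C$,
\begin{align}
\int_{\pa E}\chi_i\,X\cdot\nu&=\int_E\chi_i\Div X+O(Q),\label{L1}\\
\int_{\pa E}\chi_i\,H\,X\cdot\nu&=\int_{\pa E}\chi_i\Div_\tau X+O(Q).\label{L2}
\end{align}
The first identity is the divergence theorem. For the second, observe that $s\ge1/2$ on the support of $\chi_i$. Indeed, there $|\nabla u|\ge1/2$ if $|x-x_i|\ge3/4$, while otherwise $2u\ge(1-\eta_0)^2-9/16\ge1/4$. Put $\bn=-\nabla u/s$, which equals $\nu$ on $\pa E\setminus\Sigma$. The field
\[
W=X\Div\bn-\bn\Div X+\nabla_\bn X-\nabla_X\bn
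\]
is divergence-free, and $W\cdot\nu=HX\cdot\nu-\Div_\tau X$ on $\pa E\setminus\Sigma$. Moreover $|W|\le C(1+|A|)$ on the support of $\chi_i$. The divergence theorem for $\chi_iW$ gives \eqref{L2}.

\emph{Step 3: $|\by(E)-\bar\by|\le C\sqrt\theta$.} Apply Step 2 with $\by=\bar\by$, so that $Q=\theta$. By \eqref{label}, and by \eqref{L1} with $X=\psi\nu_i$,
\[
\bPhi(\bar\by;E)\cdot\xi=\sum_i\int_E\chi_i\big(\Div(\psi\nu_i)+\phi\big)+O(\theta).
\]
Integrating along rays from $\bar y_i$, we write $\Div(\psi\nu_i)+\phi=\Div(p_i\nu_i)$, with $p_i$ smooth and zero near $\bar y_i$. By \eqref{transport}, $p_i(\bar y_i+r\omega)=c_r\,\xi_i\cdot\omega$ for $|\omega|=1$, where $c_r$ is a bounded constant. Using \eqref{L1}, then \eqref{label}, then \eqref{L1} again,
\[
\bPhi(\bar\by;E)\cdot\xi=\sum_i\int_{\pa E}\chi_i\,p_i\,\nu_i\cdot\nu+O(\theta)=c_r\sum_i\int_{\pa E}\chi_i\,\xi_i\cdot\nu+O(\sqrt\theta)=O(\sqrt\theta).
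\]
The claim follows from \eqref{IFT}. From now on $\by=\by(E)$, and thus $Q\le C\theta$.

\emph{Step 4: the integral of $wJ$.} The quantity $J-\psi w=\lambda\psi+\pa_\nu\psi+\phi$ is a Lipschitz function of $(x,\nu)$. By \eqref{transport} its value at $(y_i+r\nu,\nu)$ is $r^{1-n}\xi_i\cdot\nu$. Hence \eqref{label} gives
\[
\int_{\pa E}wJ=r^{1-n}\sum_i\int_{\pa E}\chi_i\,w\,\xi_i\cdot\nu+O(\eps\sqrt\theta).
\]
By \eqref{L1} and \eqref{L2} with $X=\xi_i$, the right side is $O(\theta)$.

Now take $\xi=\by$. By \eqref{label}, $\sum_i\chi_i\,y_i\cdot\nu$ differs from $x\cdot\nu-r$ by $O(\sqrt\theta)$ in $L^2(\pa E)$. So \eqref{mink} yields
\[
\int_{\pa E}wJ_{\by,\by}=r^{2-n}\M+O(\eps\sqrt\theta)\ge c\theta-C\eps^2 .
\]

\emph{Step 5: the integral of $J$.} All equalities in this step hold up to $O(\theta)$. We use \eqref{label}, the bound $|H|\le C+|w|$, and the pointwise relation
\[
\Div_\tau(\psi\nu_i)+\pa_\nu\psi=\Div(\psi\nu_i)+O(|\nu-\nu_i|^2).
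\]
With \eqref{L2}, \eqref{transport} and \eqref{L1} we obtain
\begin{align*}
\int_{\pa E}J&=\sum_i\int_{\pa E}\chi_i\big(H\psi\,\nu_i\cdot\nu+\pa_\nu\psi+\phi\big)=\sum_i\int_{\pa E}\chi_i\big(\Div(\psi\nu_i)+\phi\big)\\
&=\sum_i\int_{\pa E}\chi_i\,Z_i\,\nu_i\cdot\nu=\sum_i\int_E\chi_i\Div(Z_i\nu_i).
\end{align*}
In the third equality we also used that, by \eqref{label}, the integral of $\chi_i$ over $\pa E\setminus B_{1+\tau_0}(y_i)$ is $O(\theta)$. The function $\Div(Z_i\nu_i)$ is odd about $y_i$ and supported in $\overline{B_{1/2}(y_i)}\subset K_i$. Furthermore $\int_{K_i}(1-\chi_i)\le C\int_{K_i}|Y-y_i|^2\le C\theta$. Therefore $\int_{\pa E}J=O(\theta)$.
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}

In case (F) we rescale so that $c_0=n-1$. If for some $T$ the set $E^h_T$ is empty for infinitely many $h$, then $E_t$ is empty for $t\ge T$ and Theorem~\ref{thm1} holds. We exclude this case from now on.

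All the statements below concern the iterates with $1\le kh\le T$, where $T$ is arbitrary and $h$ is small depending on $T$. Constants do not depend on $T$ or $h$, and we pass freely to subsequences of $h$. The volumes of these iterates are bounded, so by Lemma~\ref{confine} they lie in a fixed ball $B_R$.

\begin{proposition}\label{close}
After a rescaling in case {\rm(V)}, there is an integer $N\ge1$ with the following property. For every $\eta>0$ there is $T_\eta$ such that, for all $T>T_\eta$ and all sufficiently small $h$, each $E_k$ with $T_\eta\le kh\le T$ is $\eta$-close to a configuration of $N$ points. In case {\rm(V)} these sets have volume $m$.
\end{proposition}

\begin{proof}
Put $\E(G)=P(G)-(n-1)|G|$, so that $\E(F_\bx)=N\omega_n$. In Steps 1 and 2 we show that the perimeters are bounded and that, for some number $\E_\infty$, the quantities
\[
\Theta_j^h=\sum_{k(j)\le k<k(j+2)}\big(\D_k+h|f_k-c_0|^2\big)+\max_{k(j)\le k\le k(j+2)}|\E(E_k)-\E_\infty|
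\]
satisfy
\begin{equation}\label{window}
\lim_{j\to\infty}\limsup_{h\to0}\Theta^h_j=0 .
\end{equation}

\emph{Step 1: case {\rm(F)}.} By \eqref{f2} and Jensen's inequality, for $k<l$,
\begin{equation}\label{fsmall}
\sum_{k\le i<l}h|f_i-c_0|^2\le\sigma(kh)\big(1+(l-k)h\big),
\end{equation}
where $\sigma$ is bounded and $\sigma(t)\to0$ as $t\to\infty$. This is the only use of \eqref{f2} in the present proof. Minimality and Lemma~\ref{basic} give
\begin{equation}\label{energy}
\E(E_{k+1})+\tfrac12\D_k\le\E(E_k)+Ch|f_k-c_0|^2P(E_k).
\end{equation}
By \eqref{mink} and Lemma~\ref{basic}, $P(E_{k+1})\le C+C\D_k/h$. Hence $p_k=\E(E_k)+(n-1)|B_R|$, which is at least $P(E_k)$, satisfies
\[
(1+ch)p_{k+1}\le(1+Ch|f_k-c_0|^2)p_k+Ch .
\]
Iterating and using \eqref{fsmall}, we find $P(E_k)\le C$. Then \eqref{energy} and Lemma~\ref{basic} yield
\begin{equation}\label{energy2}
\E(E_{k+1})+c\D_k+ch\|H-c_0\|^2_{L^2(\pa E_{k+1})}\le\E(E_k)+Ch|f_k-c_0|^2 .
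\end{equation}

We may assume that $\E(E^h_j)$ converges to some $\E_j$ for every integer $j\ge1$. Suppose that $(\E_j)_j$ has no limit. Choose an interval $[a,b]$, $a<b$, strictly between its lower and upper limits and containing no integer multiple of $\omega_n$. By Theorem~\ref{thm3} there is $\sigma_0>0$ such that $\|H-c_0\|^2_{L^2}\ge\sigma_0$ for every admissible subset of $B_R$ with energy in $[a,b]$.

The energy increases by at most $Ch$ in one step. So there are $k<l$, with $kh$ arbitrarily large and $h$ arbitrarily small, such that $\E(E_k)<a$, $\E(E_l)\ge b-Ch$, and $\E(E_i)\in[a,b]$ for $k<i\le l$. Summing \eqref{energy2} gives
\[
b-a-Ch+c\sigma_0(l-k)h\le C\sigma(kh)\big(1+(l-k)h\big),
\]
which is impossible. Thus $\E_j\to\E_\infty$ for some $\E_\infty$, and \eqref{window} follows from \eqref{energy2} and \eqref{fsmall}.

\emph{Step 2: case {\rm(V)}.} The quantity $P(E_k)+\Lambda||E_k|-m|$ decreases by at least $\D_k$ at each step. By Helly's theorem we may assume that its value at $k=k(t)$ converges to a nonincreasing function of $t$. The limit $P_\infty$ of this function at infinity is positive, by the isoperimetric inequality. Hence $\sum\D_k$, taken over $t\le kh\le T$, is as small as we wish if $t$ is large and $h$ is small.

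By \eqref{mink} and Lemma~\ref{basic}, $h|f_k-\lambda_{k+1}|^2\le C\D_k$. So at late times $|f_k|<h^{-1/2}$, and therefore $|E_{k+1}|=m$. Put $c_0=(n-1)P_\infty/(nm)$ and rescale so that $c_0=n-1$; the scheme is invariant under parabolic scaling. Since $\lambda_k=(n-1)P(E_k)/(nm)$, we obtain \eqref{window}.

\emph{Step 3: convergence in measure.} Suppose that the proposition fails for $N=\E_\infty/\omega_n$. Then there are $\eta>0$, sequences $j\to\infty$ and $h\to0$ with $\Theta_j^h\to0$, and indices $k^*\in[k(j+1),k(j+2)]$, such that $E_{k^*}$ is not $\eta$-close to any configuration of $N$ points.

By Lemma~\ref{basic}, $\sum|E_k\Delta E_{k+1}|\to0$ over the window $k(j)\le k<k(j+2)$, and some set in the window satisfies $\|H-c_0\|_{L^2}\to0$. By Theorem~\ref{thm3}, along a subsequence all the sets in the window converge in $L^1$, uniformly in $k$, to one union $F$ of disjoint unit balls. Moreover $\E(F)=\E_\infty$, so there are $N$ balls and $P(E_k)\to P(F)$ uniformly in $k$. Consequently $\max_k\mu_{E_k}(K)\to0$ for every compact set $K$ disjoint from $\pa F$.

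\emph{Step 4: convergence in the Hausdorff sense.} We show that every limit $z$ of points of $\pa E_{k^*}$ belongs to $\pa F$. Otherwise $\overline{B_{2\delta}(z)}\cap\pa F=\emptyset$ for some small $\delta>0$. Let $S$ be the set of points of $B_{\delta/2}(z)$ that belong to none of the sets $E_k\Delta E_{k+1}$ and $\pa E_k$ in the window. Then $|S|\to|B_{\delta/2}|$.

Fix $y\in S$. Let $z_k\in\pa E_k$ be a nearest point to $y$, and put $\ell_k=d_k(y)H_{E_k}(z_k)$, so that $\ell_k\ge-(n-1)$. The sign of $d_k(y)$ does not depend on $k$, and $d_{k-1}$ is $1$-Lipschitz. So \eqref{dist} and \eqref{EL} give
\begin{align*}
d_{k-1}(y)^2&\le d_k(y)^2+2d_k(y)d_{k-1}(z_k)+Ch\\
&\le d_k(y)^2-2h(\ell_k+n-1)+Ch(1+|f_{k-1}|).
\end{align*}
Let $\tau=c\delta^2<1$ with $c$ small, and let $\mathcal I$ consist of the $\lceil\tau/h\rceil$ consecutive indices ending at $k^*$. We sum backward from $k^*$, using $|d_{k^*}(y)|\le\delta/2+o(1)$ and $\Theta^h_j\to0$. This gives
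\[
|d_k(y)|\le\delta\quad\text{for all }k\in\mathcal I,\qquad2h\sum_{k\in\mathcal I}(\ell_k+n-1)\le\delta^2 .
\]
Hence $\ell_k\le L:=\delta^2/\tau$ for at least half of the indices $k\in\mathcal I$.

On the other hand, fix $k$. By the Jacobian bound used in \eqref{par}, the points $y\in B_{\delta/2}(z)$ that satisfy $|d_k(y)|\le\delta$ and have a nearest point with $\ell_k\le L$ fill a set of measure at most $2\delta e^L\mu_{E_k}(B_{2\delta}(z))$. This tends to zero uniformly in $k$. Averaging over $k\in\mathcal I$ gives $|S|\to0$, a contradiction.

Since $E_{k^*}$ is nonempty, it follows that $N\ge1$, and that $\pa E_{k^*}$ eventually lies in any given neighborhood of $\pa F$. Together with Step 3, this shows that $E_{k^*}$ is eventually $\eta$-close to the centers of $F$. This contradicts the choice of $k^*$.
\end{proof}

\begin{proof}[\textbf{Proof of \eqref{conv} in Theorems \ref{thm1} and \ref{thm2}}]
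We fix a small $\delta>0$ and then a small $\eta\le\eta_0$. The constants $C,c$ below do not depend on these choices. Let $k_0=k(T_\eta)$ and $k_1=k(T)$. For $k_0\le k\le k_1$ and small $h$, the set $E_k$ is $\eta$-close to a configuration $\bx^k$, and $|\lambda_k-c_0|\le\delta$. Since $|E_k\Delta E_{k+1}|\le C\sqrt h$, we can order the points successively so that $|\bx^{k+1}-\bx^k|=o(1)$ as $\eta,h\to0$. Let $\by^k=\by(E_k)$, let $\theta_k$ be given by \eqref{theta}, and let $a_k,\kappa_k,\gamma_k,e_k$ be as in Proposition~\ref{step}.

\emph{Step 1: the motion of the centers.} Put $v=\by^{k+1}-\by^k$. Since $\bPhi(\by^k;E_k)=\bPhi(\by^{k+1};E_{k+1})=0$, \eqref{IFT} gives
\[
\omega_nv+o(1)|v|=\bPhi(\by^k;E_{k+1})-\bPhi(\by^k;E_k).
\]
We multiply by a vector $\xi$ with $|\xi|\le C$ and apply \eqref{s3}. By Proposition~\ref{static}, the integral over $\pa E_k$ contributes $O(h|a_k|\theta_k)$.

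In the integral over $\pa E_{k+1}$ we replace $J_{\by^k,\xi}$ by $J_{\by^{k+1},\xi}$. By \eqref{s1} this costs at most $C|v|(\sqrt{h\gamma_k}+\gamma_k)\le C\sqrt h|v|+C\gamma_k$. We then replace $\kappa_k$ by $\lambda_{k+1}$. By Proposition~\ref{static} and \eqref{s1} this costs at most $Ch|\kappa_k-\lambda_{k+1}|\eps_{k+1}\le C\gamma_k$. Thus
\[
\omega_n\,v\cdot\xi=-h\int_{\pa E_{k+1}}wJ_{\by^{k+1},\xi}+O\big(\gamma_k+h|a_k|\theta_k\big)+o(1)|v| .
\]
Taking the supremum over $|\xi|\le1$ and using Proposition~\ref{static}, we obtain
\begin{equation}\label{speed}
|\by^{k+1}-\by^k|\le C\big(h\theta_{k+1}+h|a_k|\theta_k+\gamma_k\big).
\end{equation}
Next take $\xi=\by^{k+1}$. We use $|\by^{k+1}|^2-|\by^k|^2\le2v\cdot\by^{k+1}$, the last estimate of Proposition~\ref{static}, \eqref{s1} and \eqref{speed}. For small $\eta$ and $h$ they give
\begin{equation}\label{virial}
|\by^{k+1}|^2-|\by^k|^2\le-ch\theta_{k+1}+C\big(h|a_k|\theta_k+\gamma_k\big).
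\end{equation}

\emph{Step 2: summation.} Put $\Theta=\sum_{k_0\le k\le k_1}h\theta_k$ and $\Gamma=\sum_{k_0\le k<k_1}\gamma_k$. Since $|H|\le C/\sqrt h$, we have $h\theta_{k_0}\le C$. Let $b_k=(|f_k-c_0|-\delta)_+$ in case (F) and $b_k=0$ in case (V). Then $|a_k|\le2\delta+b_k$ and $b_k\le C$. By \eqref{f2} and Jensen's inequality,
\[
\sum_khb_k\le C_\delta .
\]
From $|\M_k|\le C\min\{\theta_k,\sqrt{\theta_k}\}$ we get $|a_k||\M_k|\le C\delta\theta_k+Cb_k/\delta$. Also $\sum e_k\le1+Ch\Theta$ for small $h$. Summing \eqref{s2} therefore gives
\begin{equation}\label{sum1}
\Gamma\le C\delta\,\Theta+C_\delta .
\end{equation}
From $\theta_k\le C(1+\eps_k^2)$ and \eqref{s1},
\begin{equation}\label{sum2}
\sum_{k_0\le k<k_1}h|a_k|\theta_k\le2\delta\,\Theta+C\Gamma+C_\delta .
\end{equation}
The centers are bounded. So summing \eqref{virial} and inserting \eqref{sum1} and \eqref{sum2} yields $\Theta\le C\delta\,\Theta+C_\delta$. For small $\delta$ we conclude that $\Theta+\Gamma\le C_\delta$. By \eqref{speed},
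\[
\sum_{k_0\le k<k_1}|\by^{k+1}-\by^k|\le C_\delta,
\]
with a constant independent of $T$ and $h$.

\emph{Step 3: conclusion.} By Helly's theorem and a diagonal argument, $\by^{k(t)}\to\by(t)$ for every $t>T_\eta$ along a subsequence of $h$. The function $\by(t)$ has finite total variation on $(T_\eta,\infty)$, so it has a limit $\bx$ as $t\to\infty$.

Let $\eta'<\eta$. For $t>T_{\eta'}$ and small $h$, the set $E^h_t$ is $\eta'$-close to a configuration $\bx'$, which we order so that it is near $\bx^{k(t)}$. By the uniqueness of the zero of $\bPhi(\cdot\,;E^h_t)$, the distance $|\by^{k(t)}-\bx'|$ tends to zero with $\eta'$. Letting $h\to0$ and then $t\to\infty$, we find that $|x_i-x_j|\ge2$ for $i\neq j$, and that for every $\eta''>0$ and all large $t$
\[
\bigcup_iB_{1-\eta''}(x_i)\subset E_t\subset\bigcup_iB_{1+\eta''}(x_i),\qquad P(E_t)\le P(F_\bx)+\eta'' .
\]
Together with the lower semicontinuity of the perimeter, this is \eqref{conv} for $F=F_\bx$. In case (V) clearly $|F|=m$.
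\end{proof}

\begin{proof}[\textbf{Proof of the rate in Theorem \ref{thm2}}]
Assume that $|x_i-x_j|>2$ for $i\ne j$. Constants may now depend on $\bx$. By Proposition~\ref{close} and the convergence just proved, at late times the iterates $E=E_k$ are $\eta$-close to $\bx$ itself, with $\eta$ as small as we wish. Thus $E$ splits into $N$ parts $E^i\subset B_{1+\eta}(x_i)$ at positive distance from each other. We claim that
\begin{equation}\label{loj}
|P(E)-P(F)|\le C\eps^2 .
\end{equation}

We may assume $\eps\le\eps_0$. Let $\by=\by(E)$. On $\pa E^i$ we have $|x-y_j-r\nu|\ge c$ for $j\neq i$. So \eqref{label} gives $\sum_i\int_{\pa E^i}|x-y_i-r\nu|^2\le C\theta$. Since $\int_{\pa E^i}w\,\nu=0$, \eqref{mink} yields
\[
r\M=\sum_i\int_{\pa E^i}w\,\big((x-y_i)\cdot\nu-r\big)\le C\eps\sqrt\theta ,
\]
and hence $\theta\le C\eps^2$. With $\rho_i=|x-y_i|$, the divergence theorem gives
\[
Nn\omega_nr^{n-1}+(n-1)P(E)=\sum_i\int_{\pa E^i}\Big[\Big(\frac r{\rho_i}\Big)^{n-1}+(n-1)\frac{\rho_i}r\Big]\nu_i\cdot\nu=nP(E)+O(\theta).
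\]
As $|E|=N\omega_n$, we have $r=P(F)/P(E)$. So $P(E)^n=P(F)^n+O(\eps^2)$, which is \eqref{loj}.

By \eqref{loj}, \eqref{mink} and Lemma~\ref{basic},
\[
P(E_{k+1})-P(F)\le C\D_k/h\le C\big(P(E_k)-P(E_{k+1})\big)/h .
\]
Therefore $P(E_k)-P(F)\le Ce^{-ckh}$. Since $\lim_{h\to0}P(E^h_t)\ge P_\infty=P(F)$ for large $t$, we get $\limsup_{h\to0}\sum_{k(j)\le k<k(j+1)}\D_k\le Ce^{-cj}$. Lemma~\ref{basic} then gives $|E_t\Delta E_{t'}|\le Ce^{-cj/2}$ for $t,t'\in[j,j+1]$. Summing over $j$ completes the proof.
\end{proof}

\end{document}
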